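\documentclass[reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\de}{\mathrel{\mathop:}=}
\newcommand{\ie}{\mathrm{i}}
\newcommand{\dif}[1]{\,\mathrm{d}#1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\title[Large deviations in the mean square formula]{Large deviations of the error term in the mean square formula for $\zeta(s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M06, 11N37, 11P21; 11J25, 11B30}
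\keywords{Riemann zeta-function, Mean square theorems, Divisor and circle problems, Large deviations}

\begin{document}

\begin{abstract}
We show that the error term $E(t)$ in the mean square formula for the Riemann zeta-function exceeds $Vt^{1/4}$, with either sign, as often on $[T,2T]$ as its limiting distribution predicts, uniformly for $V$ up to a power of $\log{T}$. The same is proved in the divisor and circle problems, where the previous range was a power of $\log\log{T}$. In particular, for small $\delta>0$ the inequality $|E(t)|\leq t^{1/4}\log^{\delta}{T}$ fails on a set of measure $T\exp\left(-(\log{T})^{4\delta+o(1)}\right)$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

One of the oldest open questions about the mean values of the Riemann zeta-function is the true size of the remainder $E(T)$ in
\[
\int_{0}^{T}\left|\zeta\left(\frac{1}{2}+\ie t\right)\right|^2\dif{t} = T\log{T}-\left(1+\log{2\pi}-2\gamma\right)T+E(T).
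\]
Atkinson's formula~\cite{Atkinson} of 1949 places this function next to the error terms of the Dirichlet divisor problem and the Gauss circle problem,
\[
\Delta(t)\de\sum_{n\leq t}d(n)-t\log{t}-(2\gamma-1)t, \qquad P(t)\de\sum_{0\leq n\leq t}r(n)-\pi t,
\]
where $r(n)$ counts the representations of $n$ as a sum of two squares. Throughout the paper $R(t)$ stands for any one of $E(t)$, $\Delta(t)$ and $P(t)$. It is expected that
\begin{equation}
\label{eq:conjecture}
R(t)\ll_{\varepsilon}t^{\frac{1}{4}+\varepsilon}.
\end{equation}
Bourgain and Watt~\cite{BW} obtained the exponent $1515/4816$ for $E(t)$, and Cen, Gao, Zhang and Zhang~\cite{CGZZ} recently obtained $209/670$ for $P(t)$. Simoni\v{c} and Starichkova~\cite{SS} made Atkinson's formula explicit, and deduced $E(t)\ll t^{1/3}\log^{5/3}{t}$ with a numerical constant.

A finer conjecture, due to Soundararajan~\cite{Sound} and Lamzouri~\cite{LamDist} for $\Delta$ and $P$, says that the maximum of $t^{-1/4}|R(t)|$ on $[T,2T]$ has order
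\begin{equation}
\label{eq:maxorder}
(\log{T})^{\frac{1}{4}}(\log\log{T})^{\kappa},
\end{equation}
with $\kappa$ as in Table~\ref{tab:data}. Omega results within a power of $\log\log\log{T}$ of~\eqref{eq:maxorder} were proved in~\cite{Sound}, and for $E(t)$ by Lau and Tsang~\cite{LauTsang}. Lamzouri~\cite{LamOmega} reached~\eqref{eq:maxorder} for the positive values of $\Delta$ and the negative values of $P$. The evidence that no larger values occur is statistical, and this is our subject.

\begin{table}[h]
\centering
\begin{tabular}{lllll}
\toprule
$R$ & $a(n)$ & $\nu$ & $\beta$ & $\kappa$ \\
\midrule
$E$ & $(2/\pi)^{1/4}(-1)^n d(n)n^{-3/4}$ & $\sqrt{2/\pi}$ & $-\pi/4$ & $\frac{3}{4}\left(2^{4/3}-1\right)$ \\[2pt]
$\Delta$ & $(\pi\sqrt{2})^{-1}d(n)n^{-3/4}$ & $2$ & $-\pi/4$ & $\frac{3}{4}\left(2^{4/3}-1\right)$ \\[2pt]
$P$ & $-\pi^{-1}r(n)n^{-3/4}$ & $1$ & $\pi/4$ & $\frac{3}{4}\left(2^{1/3}-1\right)$ \\
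\bottomrule
\end{tabular}
\medskip
\caption{Data attached to the three error terms.}
\label{tab:data}
\end{table}

The formulas of Atkinson, Vorono\"{i} and Hardy approximate $t^{-1/4}R(t)$ by
\[
F_N(t)\de\sum_{n\leq N}a(n)\cos\left(2\pi\nu\sqrt{nt}+\beta\right).
\]
Since the square roots of the squarefree numbers $q$ are linearly independent over $\Q$, one is led to the random series
\[
\bR\de\sum_{q\text{ squarefree}}Y_q\left(X_q\right), \qquad Y_q(x)\de\sum_{m=1}^{\infty}a\left(qm^2\right)\cos(2\pi mx+\beta),
\]
where the $X_q$ are independent and uniformly distributed on $\R/\Z$. It converges almost surely and in $L^2$. Let $\PP_T$ and $\EE_T$ denote probability and expectation when $t$ is uniformly distributed on $[T,2T]$. In this language Heath-Brown's theorem~\cite{HB92} from 1992 reads as follows.

\begin{theorem}
\label{thm:HB}
For every fixed $V\in\R$ we have $\PP_T\left(R(t)>Vt^{1/4}\right)\to\PP(\bR>V)$ as $T\to\infty$.
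\end{theorem}

The tails of such limiting distributions were studied by Bleher, Cheng, Dyson and Lebowitz~\cite{BCDL}, by Lau~\cite{Lau} and by Lamzouri~\cite{LamDist}. For large $V$, the quantity $-\log\PP(\pm\bR>V)$ has the order of magnitude of
\[
D(V)\de V^4(\log{V})^{-4\kappa},
\]
and~\eqref{eq:maxorder} is the size of $V$ for which $D(V)\asymp\log{T}$. So the conjecture rests on the belief that the tails of $\bR$ still describe $R(t)$ when $V$ is a power of $\log{T}$. Lamzouri~\cite{LamDist} confirmed this description for $\Delta$ and $P$ when $V$ is at most about $(\log\log{T})^{1/4}$, and regarded his range as the limit of the method, given what is known about linear relations among square roots. The difficulty is that Liouville's inequality bounds a linear form in $k$ square roots from below only by a quantity which is doubly exponential in $k$, so that only about $\log\log{T}$ moments can be computed. We refer to~\cite{AFIT} for recent work on such linear forms, and to~\cite{EHS} for a bound from the Subspace Theorem, whose dependence on the radicands is ineffective.

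Our main result extends the range to a power of $\log{T}$. It also compares the two tails up to a factor $1\pm\varepsilon$ in $V$.

\begin{theorem}
\label{thm:main}
Let $R\in\{E,\Delta,P\}$ and $0<\varepsilon<1$. There exist positive constants $c(\varepsilon)$ and $V_0(\varepsilon)$ such that
\[
\frac{1}{2}\PP\big(\pm\bR>(1+\varepsilon)V\big) \leq \PP_T\left(\pm R(t)>Vt^{\frac{1}{4}}\right) \leq 2\PP\big(\pm\bR>(1-\varepsilon)V\big)
\]
for either choice of the sign, whenever $T\geq3$ and $V_0(\varepsilon)\leq V\leq(\log{T})^{c(\varepsilon)}$.
\end{theorem}

\begin{corollary}
\label{cor:main}
There exist positive absolute constants $c$, $c_1$, $c_2$ and $V_0$ such that
\[
\exp\left(-\frac{c_1V^4}{(\log{V})^{4\kappa}}\right) \leq \PP_T\left(\pm R(t)>Vt^{\frac{1}{4}}\right) \leq \exp\left(-\frac{c_2V^4}{(\log{V})^{4\kappa}}\right)
\]
for $T\geq3$ and $V_0\leq V\leq(\log{T})^c$. In particular, for fixed $0<\delta\leq c$ the set of $t\in[T,2T]$ with $|R(t)|>t^{1/4}\log^{\delta}{T}$ has measure
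\[
T\exp\left(-(\log{T})^{4\delta+o(1)}\right).
\]
\end{corollary}

Thus~\eqref{eq:conjecture} holds, with a small power of the logarithm in place of $t^{\varepsilon}$, outside a set whose density is exponentially small in a power of $\log{T}$, and the exponent $4\delta$ cannot be improved. The constant $c$ is effective but very small, and we do not approach the conjectured value $1/4$. The lower bound implies $R(t)=\Omega_{\pm}\left(t^{1/4}\log^{c}{t}\right)$, which may be compared with~\cite{CK,HI}, but most of the work goes into the upper bound.

To exclude an event of probability $e^{-D}$ we have to control the frequencies $\sqrt{n}$ up to $n\approx e^{D}$, and for this we use the following mean value estimate. As usual, $e(x)\de e^{2\pi\ie x}$.

\begin{theorem}
\label{thm:mean}
For $1<\sigma<2$ there is a constant $C=C(\sigma)$ with the following property. Let $p\geq2$, $N\geq3$ and $\log{U}\geq(p\log{N})^{C}$. If $f$ is a complex function on the squarefree numbers $q\leq N$ and $\mathcal{I}$ is an interval of length at least $U$, then
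\begin{equation}
\label{eq:mean}
\Bigg(\frac{1}{|\mathcal{I}|}\int_{\mathcal{I}}\bigg|\sum_{q}f(q)e\left(u\sqrt{q}\right)\bigg|^{p}\dif{u}\Bigg)^{\frac{1}{p}} \leq (p\log{N})^{C}\bigg(\sum_{q}|f(q)|^{\sigma}\bigg)^{\frac{1}{\sigma}}.
\end{equation}
Moreover, for $0<\varepsilon<1$ there is a constant $C'=C'(\varepsilon)$ such that for all $k\geq2$ and $N\geq3$ the inequality
\[
\left|\sqrt{n_1}+\dots+\sqrt{n_k}-\sqrt{n_{k+1}}-\dots-\sqrt{n_{2k}}\right|\leq\exp\left(-(k\log{N})^{C'}\right)
\]
has at most $(k\log{N})^{C'k}N^{(1+\varepsilon)k}$ solutions in positive integers $n_i\leq N$.
\end{theorem}

There are at least $N^k$ diagonal solutions. For $k=2$ a much sharper result is due to Robert and Sargos~\cite{RS}; the point here is the polynomial dependence on $k$.

The proof has two independent ingredients. The first one (Proposition~\ref{prop:forms}) says that after a small proportion of $s$ given square roots is discarded, the others satisfy a Liouville inequality whose exponent is polynomial in $s$. We prove it with an auxiliary polynomial and a zero estimate, as in Schneider's method in transcendence theory. It can handle only $(\log{T})^{c}$ frequencies at a time. The second one (Proposition~\ref{prop:extra}) turns this information on small sets into a moment bound for exponentially larger sets.

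The paper is organized in the following way. Section~\ref{sec:model} collects what we need about $F_N$ and $\bR$. Propositions~\ref{prop:forms} and~\ref{prop:extra} are proved in Sections~\ref{sec:forms} and~\ref{sec:extra}, and they are combined in Section~\ref{sec:moments} to give Theorem~\ref{thm:mean}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:proof}.

\section{Review of the truncated series and of the random model}
\label{sec:model}

The three lemmas of this section are essentially known, see~\cite{HB92,LamDist}. We include short proofs in order to have them in one form for all three error terms.

\begin{lemma}
\label{lem:truncation}
For $2\leq N\leq T^{1/10}$ we have $\EE_T\left|t^{-1/4}R(t)-F_N(t)\right|^2\ll N^{-1/3}$.
\end{lemma}

\begin{proof}
Let $R=E$. Atkinson's formula with $\lfloor T\rfloor$ terms in the first sum, see~\cite[Chapter 15]{Ivic} or~\cite[Theorem 1]{SS}, gives
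\[
E(t)=t^{\frac{1}{4}}\sum_{n\leq T}a(n)w(t,n)\cos{\phi(t,n)}+\Sigma_2(t)+O\left(\log^2{T}\right)
\]
on $[T,2T]$, where
\begin{gather*}
w(t,n)\de\left(1+\frac{\pi n}{2t}\right)^{-\frac{1}{4}}\sqrt{\frac{\pi n}{2t}}\left(\arsinh\sqrt{\frac{\pi n}{2t}}\right)^{-1}, \\
\phi(t,n)\de2t\arsinh\sqrt{\frac{\pi n}{2t}}+\sqrt{(\pi n)^2+2\pi nt}-\frac{\pi}{4}.
\end{gather*}
The second sum satisfies $\int_T^{2T}\Sigma_2(t)^2\dif{t}\ll T\log^4{T}$, see~\cite{HB78} or~\cite[Chapter 15]{Ivic}.

We have $w(t,n)=1+O(n/T)$ and $\phi(t,n)=\sqrt{8\pi nt}-\pi/4+O\left(n^{3/2}T^{-1/2}\right)$. Hence the part of the sum with $n\leq N$ equals $F_N(t)+O\left(N^2T^{-1/2}\right)$. Next, $\partial_t\phi(t,n)=2\arsinh\sqrt{\pi n/(2t)}$. For $m\neq n$ the derivatives of $\phi(t,m)\pm\phi(t,n)$ are therefore monotonic and $\gg\left|\sqrt{m}-\sqrt{n}\right|T^{-1/2}$ in modulus, while $w(t,n)$ is bounded and has bounded variation in $t$. By the first derivative test, the mean square of the part with $n>N$ is
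\[
\ll\sum_{n>N}a(n)^2+T^{-\frac{1}{2}}\sum_{m<n\leq T}\frac{|a(m)a(n)|}{\sqrt{n}-\sqrt{m}}\ll N^{-\frac{1}{3}}+T^{-\frac{1}{3}}.
\]
This settles the case $R=E$. In the other two cases the truncated Vorono\"{i} formulas~\cite[Chapters 3 and 13]{Ivic} give $t^{-1/4}R(t)=F_T(t)+O\left(T^{-1/5}\right)$ on $[T,2T]$, and the last estimate applies to $F_T-F_N$.
\end{proof}

Put $\rho_m\de d\left(m^2\right)m^{-3/2}$ and $\rho\de\sum_m\rho_m$. A comparison at prime powers shows that for squarefree $q$ we have
\begin{equation}
\label{eq:rho}
\left|a\left(qm^2\right)\right|\leq\rho_m|a(q)|, \qquad \left|Y_q(x)\right|\leq\rho|a(q)|.
\end{equation}
Note also that $\sum_m\rho_mm^{1/3}<\infty$. List the squarefree numbers with $a(q)\neq0$ as $q_1,q_2,\ldots$, in such a way that $b_j\de\left|a\left(q_j\right)\right|$ is non-increasing.

\begin{lemma}
\label{lem:order}
We have $b_j\asymp j^{-3/4}\log^{\kappa}(2j)$ and $q_j\ll j^2$. Consequently, for $J\geq1$,
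\begin{equation}
\label{eq:sums}
\sum_{j\leq J}b_j\asymp J^{\frac{1}{4}}\log^{\kappa}(2J), \quad \sum_{j>J}b_j^2\ll J^{-\frac{1}{2}}\log^{2\kappa}(2J), \quad \sum_{j>J}b_j^{\frac{3}{2}}\ll J^{-\frac{1}{9}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal{N}(y)$ count the $n$ with $|a(n)|\geq y^{-3/4}$, and let $\mathcal{N}_0(y)$ count the squarefree ones. By a theorem of Balasubramanian and Ramachandra~\cite{BR} and its analogue for $r(n)$, see~\cite[Lemma 3.2]{LamOmega}, we have $\mathcal{N}(y)\asymp y(\log{y})^{4\kappa/3}$ for large $y$. From~\eqref{eq:rho} we get
\[
\mathcal{N}_0(y)\leq\mathcal{N}(y)\leq\sum_{m}\mathcal{N}_0\left(\rho_m^{4/3}y\right).
\]
The $m$th term is $\ll\rho_m^{4/3}y(\log{y})^{4\kappa/3}$. So for a suitable constant $m_0$ the terms with $m>m_0$ contribute at most $\mathcal{N}(y)/2$, whence $\mathcal{N}_0\left(\rho^{4/3}y\right)\geq\mathcal{N}(y)/\left(2m_0\right)$. Therefore $\mathcal{N}_0(y)\asymp y(\log{y})^{4\kappa/3}$, which gives the order of $b_j$. The bound for $q_j$ follows from $a(q)\ll q^{-1/2}$.
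\end{proof}

By~\eqref{eq:rho},~\eqref{eq:sums} and Hoeffding's inequality there is a constant $c_3>0$ with
\begin{equation}
\label{eq:hoeffding}
\PP\Bigg(\bigg|\sum_{j>J}Y_{q_j}\left(X_{q_j}\right)\bigg|>W\Bigg)\leq2\exp\left(-\frac{c_3W^2J^{\frac{1}{2}}}{\log^{2\kappa}(2J)}\right)
\end{equation}
for $J\geq1$ and $W>0$. We will often use that $D=D(V)$ satisfies
\begin{equation}
\label{eq:VD}
V\asymp D^{\frac{1}{4}}\log^{\kappa}{D}.
\end{equation}

\begin{lemma}
\label{lem:tails}
For large $V$ we have $-\log\PP(\pm\bR>V)\asymp D(V)$.
\end{lemma}

\begin{proof}
If $J$ is a sufficiently small constant multiple of $D(V)$, then the terms with $j\leq J$ add up to at most $V/2$ in modulus. Now~\eqref{eq:hoeffding} with $W=V/2$ gives the upper bound for the probability.

For the lower bound write $Y=\pm Y_{q_j}\left(X_{q_j}\right)$. Then $\EE Y=0$, $|Y|\leq\rho b_j$ and $\EE Y^2\geq b_j^2/2$. Hence $\EE\max\{Y,0\}\geq b_j/(4\rho)$, and $Y\geq b_j/(8\rho)$ with probability at least $1/\left(8\rho^2\right)$. Let $J$ be a sufficiently large constant multiple of $D(V)$. With probability at least $\left(8\rho^2\right)^{-J}$ the terms with $j\leq J$ contribute more than $2V$ to $\pm\bR$. Independently, by~\eqref{eq:hoeffding}, the others contribute at least $-V$ with probability at least $1/2$.
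\end{proof}

\section{On linear forms in square roots}
\label{sec:forms}

In this section $q_1,\ldots,q_s$ are arbitrary distinct squarefree numbers.

\begin{proposition}
\label{prop:forms}
For $0<\eta<1$ there is a constant $C_{\eta}\geq1$ with the following property. Let $B\geq2$ be an integer and let $q_1,\ldots,q_s\leq B$ be distinct squarefree positive integers. Then there is a set $I\subseteq\{1,\ldots,s\}$ with $|I|\geq(1-\eta)s$ such that
\[
\bigg|\sum_{i\in I}c_i\sqrt{q_i}\bigg|>B^{-s^{C_{\eta}}}
\]
for all integers $c_i$, not all zero, with $\left|c_i\right|\leq B$.
\end{proposition}

Two lemmas are needed. The first one is the zero estimate of Masser~\cite{Masser} and Philippon~\cite{Philippon} for the additive group, where the proof takes only a few lines. For a set $\mathcal{S}$ we denote by $j\mathcal{S}$ the set of sums of $j$ of its elements, with $0\mathcal{S}=\{0\}$.

\begin{lemma}
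\label{lem:zero}
Let $\mathcal{S}\subset\C^d$ be a finite set which contains $0$. Suppose that a non-zero polynomial $Q$ of total degree at most $K$ vanishes on $d\mathcal{S}$. Then there is a linear subspace $H\neq\C^d$ such that $\mathcal{S}$ meets at most $K^{\codim{H}}$ cosets of $H$.
\end{lemma}

\begin{proof}
Let $Z_j$ be the set of $x\in\C^d$ such that $Q$ vanishes on $x+j\mathcal{S}$. Then $\C^d\neq Z_0\supseteq\dots\supseteq Z_d\ni0$, so $\dim{Z_j}=\dim{Z_{j+1}}$ for some $j<d$. Take an irreducible component $Z$ of $Z_{j+1}$ of this dimension. Its stabilizer $H\de\{x\colon x+Z=Z\}$ is a proper algebraic subgroup of $\C^d$, that is, a proper linear subspace.

The set $\mathcal{T}\de\left\{x\colon x+Z\subseteq Z_j\right\}$ contains $\mathcal{S}$. For $x\in\mathcal{T}$ the variety $x+Z$ is a component of $Z_j$, and so $\mathcal{T}$ is a finite union of cosets of $H$. It is also the common zero set of a family of translates of $Q$. Restricting these to a linear complement of $H$ and applying B\'{e}zout's inequality, we see that there are at most $K^{\codim{H}}$ cosets.
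\end{proof}

The second lemma will show that no such subspace exists in our situation. Its proof is the usual descent of a maximal destabilizing subspace, as in~\cite{FW}.

\begin{lemma}
\label{lem:stable}
Let $q_1,\ldots,q_n$ be distinct squarefree numbers, let $m_1,\ldots,m_n\in\Q^d$ be non-zero, and let $\tau>0$. Suppose that
\begin{equation}
\label{eq:stable}
|I|-\tau\rank\left\{m_i\colon i\in I\right\}\leq n-\tau d
\end{equation}
for all $I\subseteq\{1,\ldots,n\}$. Then for every complex subspace $H\subseteq\C^d$, at least $\tau\codim{H}$ of the vectors $z_i\de m_i/\sqrt{q_i}$ are linearly independent over $\Q$ modulo $H$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the $\Q$-span of the $z_i$, and define $\psi(H)\de\dim_{\Q}(\Gamma\cap H)-\tau\dim{H}$. Suppose first that $H$ is defined over $\Q$. If $\sum v_iz_i\in H$ with $v_i\in\Q$, and $\chi$ is a rational linear form which vanishes on $H$, then $v_i\chi\left(m_i\right)=0$ for all $i$ by the linear independence of the $1/\sqrt{q_i}$. So $v_i=0$ unless $m_i\in H$. For $H=\{0\}$ this shows that $\dim_{\Q}\Gamma=n$. In general it shows, by~\eqref{eq:stable}, that
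\begin{equation}
\label{eq:psi}
\psi(H)\leq n-\tau d.
\end{equation}

The lemma is equivalent to~\eqref{eq:psi} for all complex subspaces. Replacing $H$ by the span of $\Gamma\cap H$ does not decrease $\psi$, so it is enough to consider subspaces defined over $\mathbb{K}\de\Q\left(\sqrt{q_1},\ldots,\sqrt{q_n}\right)$. We have
\[
\psi\left(H+H'\right)+\psi\left(H\cap H'\right)\geq\psi(H)+\psi\left(H'\right).
\]
Hence, among these subspaces, the sum of two maximizers of $\psi$ is a maximizer, and there is a unique largest maximizer. The Galois group of $\mathbb{K}/\Q$ preserves $\Gamma$, and thus also $\psi$. The largest maximizer is therefore Galois invariant, so it is defined over $\Q$ and satisfies~\eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
The case $s=1$ is trivial, so let $2\leq s\leq B$. Write $\delta\de B^{-s^{C_{\eta}}}$, where $C_{\eta}$ will be large. Call $c\in\Z^s$ a \emph{relation} if $\max\left|c_i\right|\leq B$ and $\left|\sum c_i\sqrt{q_i}\right|\leq\delta$. Let $\mathcal{R}\subseteq\Q^s$ be the span of all relations, and $r\de\dim\mathcal{R}$. Some $s-r$ coordinate vectors span a complement of $\mathcal{R}$, and their indices can be taken for $I$ if $r\leq\eta s$. We assume that $r>\eta s$ and derive a contradiction.

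\emph{Step 1: vectors close to a hyperplane.} Let $L_i$ be the image of the $i$th coordinate vector in $\Q^s/\mathcal{R}$. Choose a set $I'$ which maximizes
\[
\left|I'\right|-(1+\eta)\rank\left\{L_i\colon i\in I'\right\}.
\]
This expression is positive for the full set, so $I'$ is not empty. After renumbering, $I'=\{1,\ldots,n\}$ and $L_1,\ldots,L_d$ is a basis for the span of $L_1,\ldots,L_n$.

Complete $L_1,\ldots,L_d$ to a basis of $\Q^s/\mathcal{R}$ by further vectors $L_i$. Take an $r\times s$ matrix whose rows are independent relations. Its $r$ columns outside this basis form a square matrix with determinant $m_0\neq0$. Multiplication by the adjugate expresses each remaining $m_0L_i$ in the basis, and for $i\leq n$ only $L_1,\ldots,L_d$ occur. Since $r!B^r\leq B^{2s}$, we obtain vectors $m_i=\left(m_{i1},\ldots,m_{id}\right)\in\Z^d$, $1\leq i\leq n$, with
\[
m_0L_i=\sum_{l\leq d}m_{il}L_l, \qquad \left|m_0\right|,\left|m_{il}\right|\leq B^{2s}, \qquad \bigg|m_0\sqrt{q_i}-\sum_{l\leq d}m_{il}\sqrt{q_l}\bigg|\leq B^{2s}\delta.
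\]
For $i\leq d$ this is trivial. As $B^{2s}\delta<1$, every $m_i$ is non-zero, and $d\geq1$. By the choice of $I'$, condition~\eqref{eq:stable} holds with $\tau=1+\eta$. Put
\[
\xi\de m_0^{-1}\left(\sqrt{q_1},\ldots,\sqrt{q_d}\right), \qquad z(v)\de\sum_{i\leq n}\frac{v_im_i}{\sqrt{q_i}} \quad \text{for } v\in\Z^n.
\]
Then $B^{-2s}\leq\left|\xi_l\right|\leq B$ and
\begin{equation}
\label{eq:near}
\left|\xi\cdot z(v)-\left(v_1+\dots+v_n\right)\right|\leq B^{2s}\delta\sum_{i\leq n}\left|v_i\right|.
\end{equation}
Every Galois conjugate of $z(v)$ is a point $z\left(v'\right)$ with $v_i'=\pm v_i$. So \emph{all} conjugates lie very close to a few parallel hyperplanes, which is why the degree of the field will not enter the estimates.

\emph{Step 2: the auxiliary polynomial.} Define
\[
\lambda\de\left\lceil\left(12s^3\right)^{1/\eta}\right\rceil, \qquad g\de2nd\lambda+1, \qquad K\de4dg, \qquad M\de\binom{K+d}{d}.
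\]
Then
\begin{equation}
\label{eq:K}
K\leq12s^3\lambda<(\lambda+1)^{1+\eta}.
\end{equation}
The numbers $g$ and $\xi_l^{\pm1}$, and the coordinates of $z(v)$ for $\max\left|v_i\right|\leq d\lambda$, are at most $B^{O_{\eta}(s)}$ in modulus. Also $M\leq(d+1)^K$. We put $W\de B^{C'sK}$, where the integer $C'$ depends only on $\eta$ and is large enough for the estimates below.

Let $Q$ be a polynomial in $d$ variables of total degree at most $K$, with $M$ unknown coefficients. For each of the $g$ integers $k$ with $|k|\leq nd\lambda$, let $Q_k\left(x_2,\ldots,x_d\right)$ be the restriction of $Q$ to the hyperplane $\xi\cdot x=k$, obtained by eliminating $x_1$. The coefficients of all the $Q_k$ are real linear forms in the unknowns. Each form has $\ell^1$-norm at most $W$, and their number is
\[
g\binom{K+d-1}{d-1}=\frac{gd}{K+d}M\leq\frac{M}{4}.
\]
Let $X\de2W$. Evaluate the forms at the $(X+1)^M$ points of $\{0,\ldots,X\}^M$, and divide $[-WX,WX]$ into $X^4$ equal intervals. By the box principle there is $Q\neq0$ with integer coefficients of modulus at most $X$, such that all coefficients of all $Q_k$ are at most $2WX^{-3}$ in modulus.

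\emph{Step 3: vanishing.} Let $\max\left|v_i\right|\leq d\lambda$. By~\eqref{eq:near} we can move $z(v)$ onto one of our hyperplanes by changing its first coordinate by at most $gB^{4s}\delta$. The mean value theorem gives
\[
\left|Q(z(v))\right|\leq W^2\left(X^{-3}+X\delta\right)<W^{-1},
\]
provided that $\delta<W^{-4}/4$. This condition holds for large $C_{\eta}$, because $K\ll_{\eta}s^{3+3/\eta}$ and $s\geq2$. Now $\left(q_1\cdots q_n\right)^{K/2}Q(z(v))$ is an algebraic integer, and its conjugates have the form $\pm\left(q_1\cdots q_n\right)^{K/2}Q\left(z\left(v'\right)\right)$ with $v_i'=\pm v_i$. Since $\left(q_1\cdots q_n\right)^{K/2}\leq W$, all of them have modulus less than $1$. Hence $Q(z(v))=0$.

In particular $Q$ vanishes on $d\mathcal{S}$, where $\mathcal{S}\de\left\{z(v)\colon0\leq v_i\leq\lambda\right\}$. But by Lemma~\ref{lem:stable} and~\eqref{eq:K}, the set $\mathcal{S}$ meets at least $(\lambda+1)^{(1+\eta)\codim{H}}>K^{\codim{H}}$ cosets of every subspace $H\neq\C^d$. This contradicts Lemma~\ref{lem:zero}.
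\end{proof}

\section{The extrapolation lemma}
\label{sec:extra}

For a finitely supported $f\colon\Z\to\C$ write $\widehat{f}(x)\de\sum_mf(m)e(mx)$. Norms of $f$ refer to the counting measure, and norms of $\widehat{f}$ to the Lebesgue measure on $[0,1]$. A finite set of integers is \emph{dissociated} if no non-trivial combination of its elements with coefficients in $\{-1,0,1\}$ is zero. Rudin's inequality~\cite{Rudin}, see also~\cite[Section 4.5]{TV}, states that
\begin{equation}
\label{eq:rudin}
\|\widehat{f}\|_p\leq C_{\mathrm{R}}\sqrt{p}\,\|f\|_2 \quad \text{for } p\geq2
\end{equation}
if the support of $f$ is dissociated, where $C_{\mathrm{R}}$ is an absolute constant. We need a substitute for~\eqref{eq:rudin} when something is known only about very small subsets of the support.

\begin{proposition}[Extrapolation lemma]
\label{prop:extra}
For $1<\sigma<2$ there is a constant $K_{\sigma}$ with the following property. Let $\mathcal{A}\subset\Z$ be a finite non-empty set, $p\geq2$ and $L\geq\max\{2,\log|\mathcal{A}|\}$, and let $s\geq pL^{K_{\sigma}}$ be an integer. Suppose that every subset of $\mathcal{A}$ with $2s$ elements contains a dissociated set with $s$ elements. Then
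\[
\|\widehat{f}\|_p\leq4\sqrt{s}\,\|f\|_{\sigma}
\]
for all $f$ supported on $\mathcal{A}$.
\end{proposition}

Connections between higher additive energies and dissociated subsets appear in the work of Shkredov and Yekhanin~\cite{SY}, Bateman and Katz~\cite{BK} and Bloom~\cite{Bloom}. The standard device of splitting $\mathcal{A}$ into dissociated sets saves a factor $\sqrt{s/p}$ over the trivial bound, whereas we have to save a power of $|\mathcal{A}|$. That device does suffice when $\sigma$ is extremely close to $1$, and our plan is to reduce the problem to this case. For $0<\theta<1/2$ define
\[
\Phi(p,\theta)\de\frac{1}{\theta}\log\max\left\{\|\widehat{f}\|_p\colon\operatorname{supp}{f}\subseteq\mathcal{A},\ \|f\|_{1/(1-\theta)}=1\right\}.
\]
This function is non-decreasing in $p$, and $0\leq\Phi(p,\theta)\leq\log|\mathcal{A}|$ by H\"{o}lder's inequality. The next lemma holds for every finite set $\mathcal{A}$. Its proof conditions random variables on their sum, an idea which is also central in the work of Gowers, Green, Manners and Tao~\cite{GGMT}.

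\begin{lemma}
\label{lem:entropy}
Let $0<\theta<1/2$, and let $\ell\geq2$ be an integer with $\ell^{-\theta/2}\leq1-2\theta$. If $n$ is a positive multiple of $\ell$, then
\[
(2\ell+1)\Phi(2n,\theta)\leq\Phi(2n,\theta/2)+2\ell\,\Phi(4n,\theta).
\]
\end{lemma}

\begin{proof}
Write $\Phi_0\de\Phi(2n,\theta)$, $\Phi_1\de\Phi(2n,\theta/2)$ and $\Phi_2\de\Phi(4n,\theta)$. We denote Shannon entropy by $\HH$. Recall Gibbs' inequality: $\HH(X)\leq-\EE\log{\mu(X)}$ for every probability distribution $\mu$.

Let $f$ attain the maximum in the definition of $\Phi_0$. As $2n$ is an even integer, we may assume that $f\geq0$. Then
\[
Z\de\sum_{x_1+\dots+x_n=x_{n+1}+\dots+x_{2n}}f\left(x_1\right)\cdots f\left(x_{2n}\right)=e^{2n\theta\Phi_0}.
\]
Choose a random solution $\left(X_1,\ldots,X_{2n}\right)$ of this equation with probability $\prod f\left(x_i\right)/Z$. The variables $X_1,\ldots,X_n$ are exchangeable. For $1\leq j\leq n$ put
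\[
S_j\de X_1+\dots+X_j, \qquad h_j\de\HH\left(X_1,\ldots,X_j\mid S_j\right), \qquad u\de-\frac{\EE\log{f\left(X_1\right)}}{1-\theta}.
\]
Since $f^{1/(1-\theta)}$ is a probability distribution, $\HH\left(X_1\right)\leq u$. Thus
\begin{equation}
\label{eq:hupper}
h_j\leq\HH\left(X_1,\ldots,X_j\right)\leq ju.
\end{equation}
We will bound $h_m$, where $m\de n/\ell$, from below and from above.

\emph{The lower bound.} The distribution of $\left(X_1,\ldots,X_j\right)$ is
\begin{equation}
\label{eq:law}
Z^{-1}f\left(x_1\right)\cdots f\left(x_j\right)g_j\left(x_1+\dots+x_j\right),
\end{equation}
where $g_j$ is a convolution of $2n-j$ functions, each equal to $f(x)$ or $f(-x)$. Hence
\[
\HH\left(X_1,\ldots,X_j\right)=j(1-\theta)u-\EE\log{g_j\left(S_j\right)}+\log{Z}.
\]
Parseval's identity gives $\left\|g_j\right\|_2=\|\widehat{f}\|_{4n-2j}^{2n-j}\leq e^{(2n-j)\theta\Phi_2}$. Gibbs' inequality for the distribution $g_j^2/\left\|g_j\right\|_2^2$ gives
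\[
\HH\left(S_j\right)\leq-2\EE\log{g_j\left(S_j\right)}+2\log\left\|g_j\right\|_2.
\]
Since $h_j=\HH\left(X_1,\ldots,X_j\right)-\HH\left(S_j\right)$, it follows from these relations and~\eqref{eq:hupper} that
\begin{align*}
h_j&\geq2j(1-\theta)u-\HH\left(X_1,\ldots,X_j\right)+2\log{Z}-2\log\left\|g_j\right\|_2 \\
&\geq j(1-2\theta)u+2\theta j\Phi_0-2\theta(2n-j)\left(\Phi_2-\Phi_0\right).
\end{align*}
As $\Phi_2\geq\Phi_0$, the case $j=m$ implies
\begin{equation}
\label{eq:hlower}
\frac{h_m}{m}\geq(1-2\theta)u+2\theta\Phi_0-4\theta\ell\left(\Phi_2-\Phi_0\right).
\end{equation}

\emph{The upper bound.} Let $2\leq j\leq n$. By~\eqref{eq:law}, the conditional distribution of $\left(X_1,\ldots,X_{j-1}\right)$ given $S_{j-1}$ and $X_j$ does not depend on $X_j$. The chain rule therefore gives
\begin{equation}
\label{eq:chain}
h_j-h_{j-1}=\HH\left(X_j\mid S_j\right).
\end{equation}
Fix a value $y$ of $S_j$. Let $\pi_y$ be the conditional distribution of $\left(X_1,\ldots,X_j\right)$ given $S_j=y$, and let $\mu_y$ be the common distribution of its coordinates. The function $G\de\mu_y^{1-\theta/2}$ is admissible in the definition of $\Phi_1$. Hence its $j$-fold convolution satisfies
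\[
G^{*j}(y)\leq\|\widehat{G}\|_j^j\leq e^{j\theta\Phi_1/2}.
\]
On the other hand, by Jensen's inequality,
\[
\log{G^{*j}(y)}\geq\sum_{x}\pi_y(x)\log\frac{G\left(x_1\right)\cdots G\left(x_j\right)}{\pi_y(x)}=\HH\left(\pi_y\right)-j\left(1-\frac{\theta}{2}\right)\HH\left(\mu_y\right).
\]
Averaging over $y$ and using~\eqref{eq:chain}, we obtain
\[
h_j-j\left(1-\frac{\theta}{2}\right)\left(h_j-h_{j-1}\right)\leq\frac{j\theta}{2}\Phi_1.
\]
In terms of $w_j\de h_j/j-\Phi_1$ and $\vartheta\de\theta/(2-\theta)\in(\theta/2,1/3)$, this says that
\[
w_{j-1}\leq\left(1-\frac{\vartheta}{j-1}\right)w_j.
\]
Therefore $w_m\leq\Pi w_n$, where
\[
0<\Pi\de\prod_{i=m}^{n-1}\left(1-\frac{\vartheta}{i}\right)\leq\ell^{-\vartheta}\leq1-2\theta.
\]
By~\eqref{eq:hupper}, both $w_m$ and $w_n$ are at most $u-\Phi_1$. It follows that $w_m\leq(1-2\theta)\left(u-\Phi_1\right)$: for $u\geq\Phi_1$ we use $w_m\leq\Pi w_n$, and for $u<\Phi_1$ we use $w_m\leq u-\Phi_1$. Thus
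\[
\frac{h_m}{m}\leq(1-2\theta)u+2\theta\Phi_1.
\]
When this is compared with~\eqref{eq:hlower}, the terms with $u$ cancel and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extra}]
Let $\theta_0\de1-1/\sigma<1/2$, and fix an integer $\ell\geq2$ with $\ell^{-\theta_0/2}\leq1-2\theta_0$. By convexity the same inequality holds for all $\theta\in\left(0,\theta_0\right]$. Let $p_0$ be a multiple of $2\ell$ with $p\leq p_0\leq2\ell p$, and put
\[
\alpha\de\frac{1}{2\ell+1}, \qquad M\de\left\lceil\frac{4\log{L}}{\alpha}\right\rceil, \qquad p_1\de2^Mp_0.
\]
We apply Lemma~\ref{lem:entropy} $M$ times and use the monotonicity in $p$. This gives
\begin{equation}
\label{eq:walk}
\Phi\left(p,\theta_0\right)\leq\EE\,\Phi\left(p_1,2^{-Y}\theta_0\right),
\end{equation}
where $Y$ has the binomial distribution with parameters $M$ and $\alpha$. By Markov's inequality,
\[
\PP\left(2^Y<L\right)\leq L\,\EE2^{-Y}=L\left(1-\frac{\alpha}{2}\right)^M\leq\frac{1}{L}.
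\]
Because $\Phi\leq L$, this event contributes at most $1$ to~\eqref{eq:walk}.

It remains to estimate $\Phi\left(p_1,\theta\right)$ for $2^{-M}\theta_0\leq\theta\leq\theta_0/L$. Let $f$ be supported on $\mathcal{A}$ with $\|f\|_{1/(1-\theta)}=1$. Then $f=\int_0^{\infty}f_y\dif{y}$, where $f_y$ equals $f/|f|$ on the set $\{|f|>y\}$ and vanishes elsewhere. Let $n_y$ be the size of this set. Remove from it dissociated sets of size $s$ until fewer than $2s$ elements remain. By~\eqref{eq:rudin},
\[
\|\widehat{f_y}\|_{p_1}\leq C_{\mathrm{R}}\sqrt{p_1/s}\,n_y+\min\left\{n_y,2s\right\}.
\]
The integral of $n_y$ is $\|f\|_1\leq|\mathcal{A}|^{\theta}\leq e$. The integral of $\min\left\{n_y,2s\right\}$ is the sum of the $2s$ largest values of $|f|$, which is at most $(2s)^{\theta}$. Since $8^M\leq8L^{9/\alpha}$ and $L\geq2$, we can choose $K_{\sigma}$ so large that $s\geq\left(eC_{\mathrm{R}}/\theta_0\right)^28^Mp_0$. Then
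\[
\|\widehat{f}\|_{p_1}\leq2^{-M}\theta_0+(2s)^{\theta}\leq(1+\theta)(2s)^{\theta},
\]
and so $\Phi\left(p_1,\theta\right)\leq1+\log(2s)$. Now~\eqref{eq:walk} gives $\Phi\left(p,\theta_0\right)\leq2+\log(2s)$. The proposition follows because $\left(2e^2s\right)^{\theta_0}\leq4\sqrt{s}$.
\end{proof}

\section{Estimation of high moments}
\label{sec:moments}

For a function $f$ on the squarefree numbers $q\leq N$, let $\mathcal{M}_p(f;U)$ be the supremum of the left-hand side of~\eqref{eq:mean} over all intervals of length at least $U$. Write $C_0\de C_{1/2}$ for the constant from Proposition~\ref{prop:forms} with $\eta=1/2$.

\begin{lemma}
\label{lem:moments}
Let $N\geq3$ and $S\geq2$ be integers, $p\geq2$ and $U\geq N^{S^{C_0}+1}$.
\begin{enumerate}
\item If $f$ is supported on $k\leq S$ numbers, then $\mathcal{M}_p(f;U)\ll\sqrt{pk}\,\|f\|_{\infty}$.
\item If $1<\sigma<2$ and $S=2\left\lceil p(2\log{N})^{K_{\sigma}}\right\rceil$, then $\mathcal{M}_p(f;U)\ll\sqrt{S}\,\|f\|_{\sigma}$.
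\end{enumerate}
The implied constants are absolute.
\end{lemma}

\begin{proof}
Write $U\sqrt{q}=m_q+\delta_q$ with $m_q\in\Z$ and $\left|\delta_q\right|\leq1/2$. The $m_q$ are distinct since $U\geq N^2$. For $u=u_0+Ux$ with $0\leq x\leq1$ we have
\[
e\left(u\sqrt{q}\right)=e\left(u_0\sqrt{q}\right)e\left(m_qx\right)\sum_{l=0}^{\infty}\frac{(\pi\ie x)^l}{l!}\left(2\delta_q\right)^l.
\]
An interval $\mathcal{I}$ of length at least $U$ is covered by at most $2|\mathcal{I}|/U$ intervals of length $U$. So Minkowski's inequality yields
\begin{equation}
\label{eq:transfer}
\mathcal{M}_p(f;U)\leq2e^{\pi}\max_{|g|\leq|f|}\bigg\|\sum_{q}g(q)e\left(m_qx\right)\bigg\|_p.
\end{equation}

If $\sum c_qm_q=0$ with $c_q\in\{-1,0,1\}$, then $\left|\sum c_q\sqrt{q}\right|\leq N/(2U)<N^{-S^{C_0}}$. By Proposition~\ref{prop:forms} with $B=N$, every set of at most $S$ of the integers $m_q$ therefore has a dissociated subset which contains at least half of its elements. The second assertion now follows from~\eqref{eq:transfer} and Proposition~\ref{prop:extra}, with $s=S/2$ and $L=2\log{N}$.

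For the first assertion we remove such subsets repeatedly. This partitions the set of the $m_q$ with $f(q)\neq0$ into dissociated sets of sizes at most $k,k/2,k/4,\ldots$, and we apply~\eqref{eq:rudin} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
We may assume that $N$ is an integer. Inequality~\eqref{eq:mean} is the second part of Lemma~\ref{lem:moments}, as constants can be absorbed into powers of $p\log{N}>2$.

For the second claim take $p=2k$, $\sigma=2/(1+\varepsilon)$ and $U=\exp\left((p\log{N})^{C}\right)$. The Fourier transform of $U^{-1}\max\{0,1-|u|/U\}$ is non-negative, and it is at least $4/\pi^2$ on $[-1/(2U),1/(2U)]$. Hence the number of tuples for which the alternating sum is at most $1/(2U)$ in modulus is
\[
\ll\frac{1}{2U}\int_{-U}^{U}\bigg|\sum_{n\leq N}e\left(u\sqrt{n}\right)\bigg|^{2k}\dif{u}.
\]
Write $n=qm^2$, and apply~\eqref{eq:mean} for each $m$ with $\mathcal{I}=[-mU,mU]$. The $2k$th root of the last expression is then at most
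\[
(2k\log{N})^{C}\sum_{m}\left(N/m^2\right)^{\frac{1}{\sigma}}=\zeta(1+\varepsilon)(2k\log{N})^{C}N^{\frac{1+\varepsilon}{2}},
\]
and the claim follows for a suitable $C'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}
\label{sec:proof}

Write $D=D(V)$. By Lemma~\ref{lem:tails} there is an absolute constant $A_0\geq2$ such that $p\de A_0D$ satisfies
\begin{equation}
\label{eq:p}
e^{-p}\leq e^{-D}\,\PP(\pm\bR>2V)
\end{equation}
for large $V$. Events of probability $O\left(e^{-p}\right)$ are therefore negligible. Let $A\geq1$ and $0<\eta<1$ be constants which will be chosen in terms of $\varepsilon$, and define
\[
N\de\left\lceil e^{3p}\right\rceil, \qquad J\de\lceil AD\rceil, \qquad U\de\frac{1}{4}\sqrt{T}.
\]
Let $C$ be the constant from Theorem~\ref{thm:mean} for $\sigma=3/2$, and let $J_1$ be the least number of the form $2^iJ$, $i\geq0$, which exceeds $(p\log{N})^{14C}$.

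From now on $V$ is sufficiently large in terms of $\varepsilon$, $A$ and $\eta$, and all implied constants are absolute. In particular $\log(2J)\ll\log{D}$ and $N\geq J^5$. We require that
\begin{equation}
\label{eq:conditions}
\begin{gathered}
N^{J^{C_{\eta}}}\leq T^{\frac{1}{10}}, \qquad \left(2J^5+1\right)^Je^{p}\leq T^{\frac{1}{4}}, \\
U\geq N^{J_1^{C_0}+1}, \qquad \log{U}\geq(p\log{N})^{C}.
\end{gathered}
\end{equation}
The numbers $p$, $\log{N}$, $J$ and $J_1$ are bounded by a fixed power of $D\leq V^4$. Hence~\eqref{eq:conditions} holds for $V\leq(\log{T})^{c}$ if $c$ is small in terms of $\eta$.

By Lemma~\ref{lem:order} we have $q_j\leq N/J^2$ for $j\leq J$. Proposition~\ref{prop:forms} with $B=N$ provides a set $I\subseteq\{1,\ldots,J\}$ with $|I|\geq(1-\eta)J$ and
\begin{equation}
\label{eq:separated}
\bigg|\sum_{j\in I}c_j\sqrt{q_j}\bigg|>T^{-\frac{1}{10}} \quad \text{for all integers } c_j \text{ with } 0<\max\left|c_j\right|\leq J^5.
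\end{equation}
We split
\begin{equation}
\label{eq:split}
F_N(t)=\mathcal{F}_1(t)+\mathcal{F}_2(t)+\mathcal{F}_3(t),
\end{equation}
where the three sums contain the terms $n=q_jm^2\leq N$ with $j\in I$, with $j\leq J$ and $j\notin I$, and with $j>J$, respectively. In the same way $\bR=\bR_1+\bR_2+\bR_3$.

\subsection{The distribution of $\mathcal{F}_1$}

For $x\in(\R/\Z)^I$ put $G(x)\de\sum_{j\in I}Y_{q_j}\left(x_j\right)$, so that $\bR_1$ is the value of $G$ at a uniformly distributed point. Let $x(t)\de\left(\nu\sqrt{q_jt}\right)_{j\in I}$. The terms of $G(x(t))$ which are missing from $\mathcal{F}_1(t)$ have $m>J$. By~\eqref{eq:sums},
\[
\sum_{j\leq J}b_j\sum_{m}\rho_m\min\left\{1,\frac{m}{J}\right\}\ll J^{-\frac{1}{3}}\sum_{j\leq J}b_j\ll1.
\]
In view of~\eqref{eq:rho}, this shows that
\begin{equation}
\label{eq:F1}
\mathcal{F}_1(t)=G(x(t)+y)+O(1) \quad \text{whenever} \quad \max_{j\in I}\left|y_j\right|\leq\frac{1}{J}.
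\end{equation}

Let the $y_j$ be random variables, independent of each other and of $t$, whose density on $[-1/2,1/2]$ is proportional to $\cos^{2J^5}(\pi y)$. This density is a trigonometric polynomial of degree $J^5$, and its normalizing factor is at most $2J^5+1$. Since $\cos(\pi y)\leq e^{-\pi^2y^2/2}$ on this interval, the condition in~\eqref{eq:F1} fails with probability at most $J\left(2J^5+1\right)e^{-J^3}\leq e^{-p}$.

The random point $x(t)+y$ has a density on $(\R/\Z)^I$, which is a trigonometric polynomial of degree at most $J^5$ in each variable. For $\omega\neq0$ integration by parts gives $\EE_Te\left(\omega\sqrt{t}\right)\ll|\omega|^{-1}T^{-1/2}$. So, by~\eqref{eq:separated}, every non-constant Fourier coefficient of this density is $O\left(T^{-1/4}\right)$. By~\eqref{eq:conditions} the density equals $1+O\left(e^{-p}\right)$. Together with~\eqref{eq:F1} this proves that
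\begin{multline}
\label{eq:compare}
\PP\left(\pm\bR_1>W+\frac{\varepsilon V}{3}\right)-O\left(e^{-p}\right)\leq\PP_T\left(\pm\mathcal{F}_1>W\right) \\
\leq\PP\left(\pm\bR_1>W-\frac{\varepsilon V}{3}\right)+O\left(e^{-p}\right)
\end{multline}
uniformly for $W\in\R$.

\subsection{Bounding $\mathcal{F}_2$}

At most $\eta J$ indices occur here. Because $b_j$ is non-increasing,~\eqref{eq:rho},~\eqref{eq:sums} and~\eqref{eq:VD} give the pointwise estimate
\begin{equation}
\label{eq:F2}
\left|\mathcal{F}_2(t)\right|,\left|\bR_2\right|\leq\rho\sum_{j\leq\eta J}b_j\ll(\eta A)^{\frac{1}{4}}V.
\end{equation}

\subsection{Bounding $\mathcal{F}_3$}

The terms of $\mathcal{F}_3$ with a given $m$ form the real part of $\sum_qf_m(q)e\left(u\sqrt{q}\right)$, where $u=m\nu\sqrt{t}$. Here $f_m$ is supported on the numbers $q_j\leq N$ with $j>J$, and $\left|f_m\left(q_j\right)\right|\leq\rho_mb_j$. When $t$ runs through $[T,2T]$, the variable $u$ runs through an interval $\mathcal{I}$ of length $m\nu\left(\sqrt{2}-1\right)\sqrt{T}\geq U$, and its density is $O(1/|\mathcal{I}|)$. Hence
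\[
\left(\EE_T\left|\mathcal{F}_3\right|^p\right)^{\frac{1}{p}}\ll\sum_{m}\mathcal{M}_p\left(f_m;U\right).
\]

We divide the range $J<j\leq J_1$ into blocks $k<j\leq2k$ with $k=2^iJ$. By the first part of Lemma~\ref{lem:moments} with $S=J_1$, their total contribution to $\mathcal{M}_p\left(f_m;U\right)$ is
\[
\ll\rho_m\sum_{k}\sqrt{pk}\,b_k\ll\rho_m\sqrt{p}\,J^{-\frac{1}{4}}\log^{\kappa}(2J)\ll\rho_mA^{-\frac{1}{4}}V.
\]
For $j>J_1$ we use~\eqref{eq:mean} with $\sigma=3/2$ and the last bound in~\eqref{eq:sums}. This range contributes
\[
\ll\rho_m(p\log{N})^{C}J_1^{-\frac{2}{27}}\leq\rho_m.
\]
Summing over $m$, we get $\left(\EE_T\left|\mathcal{F}_3\right|^p\right)^{1/p}\ll A^{-1/4}V$. If $A$ is large enough in terms of $\varepsilon$, Markov's inequality gives the first of the estimates
\begin{equation}
\label{eq:F3}
\PP_T\left(\left|\mathcal{F}_3\right|>\frac{\varepsilon V}{9}\right)\leq e^{-p}, \qquad \PP\left(\left|\bR_3\right|>\frac{\varepsilon V}{9}\right)\leq e^{-p}.
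\end{equation}
The second one follows from~\eqref{eq:hoeffding}, where the modulus of the exponent is $\gg\varepsilon^2\sqrt{A}\,D$. All three terms in~\eqref{eq:split} are now under control.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $A$ so that~\eqref{eq:F3} holds. Then choose $\eta$ so that the quantities in~\eqref{eq:F2} are at most $\varepsilon V/9$, and finally choose $c(\varepsilon)$ so that~\eqref{eq:conditions} holds. By Lemma~\ref{lem:truncation} and Chebyshev's inequality,
\[
\PP_T\left(\left|t^{-\frac{1}{4}}R(t)-F_N(t)\right|>1\right)\ll N^{-\frac{1}{3}}\leq e^{-p}.
\]
Outside events of probability $O\left(e^{-p}\right)$ we therefore have
\[
\left|t^{-\frac{1}{4}}R(t)-\mathcal{F}_1(t)\right|\leq\frac{\varepsilon V}{3}, \qquad \left|\bR-\bR_1\right|\leq\frac{\varepsilon V}{3}.
\]
Combining this with~\eqref{eq:compare}, we arrive at
\begin{multline*}
\PP\big(\pm\bR>(1+\varepsilon)V\big)-O\left(e^{-p}\right)\leq\PP_T\left(\pm R(t)>Vt^{\frac{1}{4}}\right) \\
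\leq\PP\big(\pm\bR>(1-\varepsilon)V\big)+O\left(e^{-p}\right).
\end{multline*}
By~\eqref{eq:p} each error term is $O\left(e^{-D}\right)$ times the corresponding main term. This proves the theorem for $V\geq V_0(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} with $\varepsilon=1/2$ and Lemma~\ref{lem:tails}, and note that $D(V/2)\asymp D(V)\asymp D(3V/2)$. The last assertion is the case $V=\log^{\delta}{T}$.
\end{proof}

\end{document}
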